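# Alternating condensates and re-entrant critical temperatures of spin-1 bosons in a cubic optical lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dynamical mean-field calculations have indicated that the condensation temperatures of strongly correlated spin-1 lattice bosons depend non-monotonically on the magnetization. We prove a stronger form of this effect for the full three-dimensional spin-1 Bose–Hubbard model, with no occupation cutoff. At small hopping and non-integer filling, the magnetic field selects one Zeeman component, and the other two have exponentially decaying correlations at every temperature. Near integer filling, the selected component condenses at a positive temperature in the thermodynamic limit. As the magnetization grows, the condensate alternates between $m_F=+1$ and $m_F=-1$ for antiferromagnetic interactions, and between $m_F=0$ and $m_F=+1$ for ferromagnetic ones. The critical temperatures vanish exactly and then revive, and the number of revivals grows without bound with the filling.

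## Introduction

The Zeeman components of a spin-1 Bose gas need not condense at the same temperature. For weak interactions, such multistep condensation has been both predicted and observed [1].

Zan, Liu, Wu and Li [2] studied the strongly correlated lattice gas with bosonic dynamical mean-field theory (BDMFT) and reported two anomalies. For antiferromagnetic interactions, the critical temperature of $m_F=-1$ falls to zero and then rises with the magnetization. For ferromagnetic interactions, that of $m_F=0$ has a local minimum. Earlier mean-field work had found that a Mott insulator can melt into a superfluid polarized along or against the field [3,4]. The underlying single-site level crossings are described in Refs. [4,5]. All these treatments of the superfluid are approximate in three dimensions.

Rigorous results include the ground-state spin at zero field [6], the scalar Mott phase [7], and condensation of hard-core bosons at half filling [8]. The last uses reflection positivity, which is not available for the spin-1 model. Two recent preprints [9] prove condensation of dilute spinless hard spheres in the continuum. We know of no proof of either anomaly.

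In this paper we prove both anomalies at strong coupling near integer filling. We also show that the minima are exact zeros, locate them, and show that they repeat. The last stage of our condensation proof follows the strategy of Ref. [9]: trajectory midpoints are shifted along random routes, and normalizations cancel in a second moment. That strategy builds on Refs. [10,11]. We use no theorem of Ref. [9], and give the full argument for a lattice gas on a fluctuating spinor Mott background.

## Methods

### The Model

On a cubic torus $\Lambda$ with $V$ sites, let

$$H=-t\sum_{\langle x,y\rangle,\sigma}(a^\dagger_{x\sigma}a_{y\sigma}+\mathrm{h.c.})+\sum_x(h_x-\mu n_x),$$

$$h=\frac{U_0}{2}n(n-1)+\frac{U_2}{2}(\mathbf S^2-2n)-bS^z+q(n_1+n_{-1}).$$

This is the Hamiltonian of Ref. [2] with $b=-p$. We set $U_0=k_B=1$ and assume $t>0$, $-1<U_2<1/2$ and $U_2\ne0$. Both pair energies, $1+U_2$ and $1-2U_2$, are then positive. Distances are taken in the maximum norm.

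We choose $\mu$ so that the Gibbs state has filling $\langle n_x\rangle=\rho=k+\delta$, with integer $k\ge0$ and $0<\delta<1$. Write $M_z=\langle S_x^z\rangle$. Component $\sigma$ is *condensed* if

$$\liminf_{V\to\infty}V^{-2}\sum_{x,y}\langle a^\dagger_{x\sigma}a_{y\sigma}\rangle>0.$$

Let $T_c^\sigma$ be the supremum of the positive temperatures at which this holds, or zero if there are none.

Let $E_n$ be the lowest $n$-atom eigenvalue of $h$. We use the following single-site condition. It is open in the parameters and is verified in the Results.

**(H)** For some $\mu_*$, the quantity $E_n-\mu_*n$ is minimal exactly at $n=k$ and $n=k+1$. The corresponding ground states $g_0,g_1$ are nondegenerate. Their magnetizations $M_0,M_1$ satisfy $\sigma_*:=M_1-M_0\in\{-1,0,1\}$.

Put $w=|\langle g_1,a^\dagger_{\sigma_*}g_0\rangle|$, which is shown below to be positive.

**Theorem 1.** Assume (H) and fix any $\delta\in(0,1)$. For all sufficiently small $t$, all $T>0$ and all $\sigma\neq\sigma_*$,

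$$|\langle a^\dagger_{x\sigma}a_{y\sigma}\rangle|\le C(1+T)e^{-|x-y|},$$

uniformly in $V$. In particular $T_c^\sigma=0$. For $T\le\sqrt t$, one also has $M_z=M_0+\sigma_*\delta+O(t^{1/4})$.

**Theorem 2.** There are absolute constants $\delta_0,c_0>0$ with the following property. Assume (H) and $\bar\delta:=\min(\delta,1-\delta)<\delta_0$. Then for all sufficiently small $t$,

$$T_c^{\sigma_*}\ge c_0w^2t\,\bar\delta .$$

The thresholds for $t$ depend on $h$ and $\rho$, but not on $V$.

### Worldlines and local bounds

If $U_2>0$, replace $a_0$ by $ia_0$. All off-diagonal Fock matrix elements of $H$ are then nonpositive. A *sector* is a joint eigenspace of $n$ and $S^z$ on one site. Since $h$ is irreducible in each sector, $g_0$ and $g_1$ are strictly positive in theirs, and so $w>0$.

Expand $Z=\mathrm{Tr}\,e^{-\beta H}$ in $t$. A configuration consists of the hops (time, directed bond and species), the sector history of each site, and the Fock states at times $0$ and $\beta/2$. Its weight is $t^{\#\text{hops}}\prod_xW_x$, where $W_x\ge0$ depends only on the history of $x$. This defines a probability measure $\mathbb P$.

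Let $Q_x$ project onto the sectors other than those of $g_0,g_1$. Choose $\Delta>0$ so that, for $\mu$ near $\mu_*$, every level of $h-\mu n$ other than $g_0,g_1$ lies at least $2\Delta$ above the minimum. Put $\tau_0=t^{-1/2}$. We will use Hölder's inequality for traces: if $v_j\ge0$ and $\sum v_j=\beta$, then

$$\Big|\mathrm{Tr}\prod_jO_je^{-v_jH_j}\Big|\le\prod_j\|O_j\|\,(\mathrm{Tr}\,e^{-\beta H_j})^{v_j/\beta}.\tag{1}$$

**Lemma 1.** Let $t$ be small. Then $\langle n_x^2\rangle\le C(1+T)$. Let $\mathcal E$ and $\mathcal S$ be finite unions of time intervals on bonds and on sites, with total lengths $|\mathcal E|$ and $|\mathcal S|$. For $\beta\ge\tau_0$,

$$\mathbb E\Big[\tau_0^{\#\text{hops in }\mathcal E}\,e^{\Delta\int_{\mathcal S}Q}\Big]\le e^{C(|\mathcal E|+|\mathcal S|)/\tau_0}.\tag{2}$$

If $\beta<\tau_0$, $\mathcal S$ is empty and $\mathcal E$ consists of $m$ bonds at all times, the bound is $C^m$. If a bounded operator $O$ is inserted at time $0$, these two bounds acquire a factor $\|O\|$.

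*Proof.* We first bound $\mu$. The entropy per site at filling $\rho$ is bounded, so the pressure $(\beta V)^{-1}\log Z$ is at most $CT+C+\mu\rho$. The uniform mixture of states with $m$ atoms per site gives the variational lower bound $T\log\binom{m+2}{2}-C_m+\mu m$. Taking $m$ large shows that $\mu\le C$ at every temperature.

Now let $H'$ have any $\mu\le C$, bond amplitudes $t_e\in[0,1]$, and extra terms $-\Delta Q_x$ at some sites. In an eigenbasis, $v\ge1-e^{-v}$ gives

$$\beta\langle O^\dagger[H',O]\rangle'\ge\langle O^\dagger O-OO^\dagger\rangle'.$$

Take $O=a_{x\sigma}$ and sum over $\sigma$. The interaction contributes minus twice its value at $x$, so

$$c\langle n_x(n_x-1)\rangle'\le C\max_y\langle n_y\rangle'+3T.$$

Hence $\max_x\langle n_x^2\rangle'\le C(1+T)$, and therefore

$$|\partial\log Z'/\partial t_e|\le C(\beta+1).\tag{3}$$

For $\beta\ge\tau_0$, (3) shows that the pressure tends to $\max_n(\mu n-E_n)$ as $t\to0$, uniformly in $V$ and $\beta$. The slope of this limit jumps from $k$ to $k+1$ at $\mu_*$. By convexity, $\mu\to\mu_*$.

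The left side of (2) is $Z^{-1}\mathrm{Tr}\prod_je^{-v_jH_j}$. Here $H_j$ has amplitude $\sqrt t$ on the selected bonds and the term $-\Delta Q_x$ on the selected sites. By (3), each selected bond changes the logarithm of the partition function by at most $C(\beta+1)\sqrt t$. For a selected site, switch off its bonds, add $-\Delta Q_x$, and switch the bonds on again. This costs at most $C\beta t+C\le C\beta/\tau_0$. Inequality (1) now gives all the claims. ∎

### Proof of Theorem 1

The charge

$$Y_x=S_x^z-M_0-\sigma_*(n_x-k)$$

vanishes in the sectors of $g_0$ and $g_1$, and its sum is conserved. Let $\sigma\ne\sigma_*$ and $d=|x-y|>0$. At time $0$ insert $O=a^\dagger_{x\sigma}a_{y\sigma}\mathbf 1[n_x+n_y\le m]$, which has nonnegative entries and norm at most $m$.

In each configuration, $Y$ is a flow with one source and one sink. Thus $(x,0)$ and $(y,0)$ are connected through hops and through time segments on which $Q=1$.

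For $\beta\ge\tau_0$, divide the time circle into intervals of length between $\tau_0$ and $2\tau_0$, starting at $0$. A *slot* is a site together with one interval. Every slot met by the connection either contains a hop or has $Q=1$ throughout. So there is a self-avoiding path of $d$ such slots starting next to $(x,0)$, and there are at most $2\cdot8^d$ possible paths.

Each path contains at least $d/7$ slots of which no two can share a hop. Applying (2) to these gives

$$\langle O\rangle\le2m\,8^d\big(C/\tau_0+Ce^{-\Delta\tau_0}\big)^{d/7}\le2me^{-2d}$$

for small $t$. For $\beta<\tau_0$, there is a self-avoiding path of $d$ bonds that each carry a hop. Lemma 1 then gives $\langle O\rangle\le m(C/\tau_0)^d$.

The omitted part, with $n_x+n_y>m$, contributes at most $\langle(n_x+n_y)^2\rangle/m$. Taking $m=e^d$ proves the decay.

Finally, (2) and Jensen's inequality give $\langle Q_x\rangle\le C\sqrt t$ for $\beta\ge\tau_0$. Since $Y_x=Y_xQ_x$, Cauchy–Schwarz gives $|\langle Y_x\rangle|\le Ct^{1/4}$. ∎

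### Reduction to hard-core trajectories

The rest of the Methods proves Theorem 2. We take $\bar\delta=\delta$, and call a site occupied in the sector of $g_1$ and empty in that of $g_0$. For $\bar\delta=1-\delta$, exchange these names.

Measure time in units of $1/(w^2t)$. Up to a constant, the compression of $H$ to $\mathrm{span}(g_0,g_1)$ on every site is the hard-core Hamiltonian

$$-\sum_{\langle x,y\rangle}(d_x^\dagger d_y+\mathrm{h.c.})+(6-\lambda)\sum_xd_x^\dagger d_x,\tag{4}$$

where $\lambda$ is an affine function of $\mu$. We set

$$\beta=L^2,\qquad\lambda=K/L^2,\qquad K_0\le K\le K_1.$$

The absolute constants $K_0,K_1$ are chosen below. We then take the integer $L$ large, then $t$ small, and finally $V\to\infty$. The filling is matched at the end.

A trajectory of duration $v$ has weight $e^{\lambda v}\mathbb W$. Here $\mathbb W$ describes the walk with jump rate one in each of the six directions, with counting measure on its starting point. We use the standard Gaussian bounds for its kernel $p_v$ and for the kernel killed outside a box [12].

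Define

$$J=\lceil\log L\rceil,\quad r=\lceil(\log\log L)^2\rceil,\quad R=J^2L,\quad\theta=J^{-1/2},\quad\tau=\theta L^2,\quad\varepsilon=w^2\sqrt t.$$

Thus $\varepsilon$ is $\tau_0$ in the new units. A site is *nice* if it stays in the two low sectors and its hop times are at least $\varepsilon$ from each other and from $0,\pm\tau,\beta/2$.

Let $W_x^0$ be the site weight after compression to $\mathrm{span}(g_0,g_1)$. At a nice site, each on-site propagator equals its ground-state part entrywise, up to a factor $1+O(e^{-\Delta\tau_0})$. There are $O(L^2/\varepsilon)$ propagators, so $|W_x/W_x^0-1|\le\varepsilon$ for small $t$.

Independently declare each nice site *clean* with probability $(1-\varepsilon)W_x^0/W_x\ge1-2\varepsilon$. Clean sites then have exactly the weight $(1-\varepsilon)W_x^0$. This construction has two properties.

**(P1)** For any $\eta>0$ and $L$, and all small $t$, every set $S$ satisfies $\mathbb P(\text{no site of }S\text{ is clean})\le\eta^{|S|}$.

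Indeed, a site that is not nice has a hop near a special time, two hops less than $\varepsilon$ apart, or $Q=1$ for a time $\varepsilon$. Cover these possibilities by intervals of length comparable to $\varepsilon$. Their bounds from (2) sum to

$$C\sqrt t+C(L^2/\varepsilon)(t+e^{-c\tau_0})\longrightarrow0.$$

By (2), the bounds multiply over nonadjacent sites.

**(P2)** Let $\mathbb P_D$ be the measure obtained by compressing $H$ only on the sites of $D$. Then $\mathbb P(E\cap\{D\text{ is clean}\})\le\mathbb P_D(E)$, because compression decreases the partition function.

Partition $\Lambda$ by three nested grids into *regions*, *cells* and *blocks*. Their sides lie in $[R,2R]$, $[rL,2rL]$ and $[L,2L]$, respectively. A region $z$ contains $O(J^6)$ blocks. Let $z^j$ be its $jR$-neighbourhood.

A family of events $E_z$ is *rare* if, for any $\eta>0$, taking $L$ large and then $t$ small gives

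$$\mathbb P\Big(\bigcap_{z\in\mathcal A}E_z\Big)\le\eta^{|\mathcal A|}\quad\text{for every set }\mathcal A\text{ of regions}.$$

Finite unions of rare families are rare, and it suffices to consider sets $\mathcal A$ whose neighbourhoods $z^{20}$ are disjoint. By (P1), an unclean site in $z^{20}$ is rare. By (P2), we may therefore prove rarity under $\mathbb P_D$ with $D=\bigcup_{z\in\mathcal A}z^{20}$.

We write each estimate for one region. The estimates delete trajectories, insert trajectories, or use independent coins. Performing these operations simultaneously in all $z\in\mathcal A$ multiplies the bounds.

### Density bounds

Deleting a piece of worldline in $D$ leaves a configuration of the trace with $d_x$ inserted at the start of the piece and $d_y^\dagger$ at its end. Dropping the requirement that the other particles avoid the piece gives an upper bound. By (1), the normalized trace is at most the product of the norms of the insertions.

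Call a piece *fast* if it does one of the following:

- it makes $J$ jumps within unit time;
- it has integer end times, duration at most $\beta$, and endpoints more than $JL$ apart;
- it spans $[-\tau,\tau]$ and makes more than $20\tau$ jumps there.

Since $\|d_x\|=1$, any prescribed sequence of hops in $D$ has probability density at most one. The expected number of pieces of the first kind in $z^{20}$ is thus at most $CR^3\beta6^J/(J-1)!$. Deletion bounds the other two kinds by $L^Ce^{-cJ^2}$ and $L^Ce^{-c\tau}$.

All three bounds are smaller than every power of $1/L$. In the absence of fast pieces, a particle in $z^{19}$ moves at most $2JL$ in a time $\beta$, forwards or backwards.

A *strand* on a time window is a worldline restricted to that window. We write $s_-,s_+$ for its endpoints, and $N_B$ for the number of particles in a block $B$.

**Lemma 2.** There is $A=A(K_1)$ such that the following event has a rare complement: $z^{20}$ has no fast piece, and $N_B\le AL$ at times $\pm\beta/4,\beta/2$ for every block meeting $z^{15}$. Under $\mathbb P_D$, it fails with probability smaller than every power of $1/L$.

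Let $\mathbf 1_z$ be its indicator. Fix one of the windows $[-\beta/2,0]$, $[0,\beta/2]$, $[-\tau,\tau]$. The strands meeting $z^{10}$ satisfy, for all $m$ and $F\ge0$,

$$\mathbb E_D\Big[\mathbf 1_z\sum_{s_1,\dots,s_m\text{ distinct}}F(s_1,\dots,s_m)\Big]\le\int F\,d\nu^{\otimes m},\qquad\nu=CL^{-2}\mathbb W.\tag{5}$$

*Proof.* Restrict to an event on which $N_B\le m_B$ at a time $v_0$. Delete trajectories running from $v_0$ to $v_0+\beta$. For each, record its initial block $B$, its final block $B'$, and its restriction $s$ to a central window of length at most $\beta/2$.

Each of the two remaining time intervals contributes a kernel $p_v(x)\le CL^{-3}e^{-|x|/L}$. On $N_B\le m_B$, the operator $\sum_{x\in B}d_x$ has norm at most $(|B|m_B)^{1/2}$. The factorial moment measures are therefore bounded by products of

$$CL^{-3}(m_Bm_{B'})^{1/2}e^{-(|B-s_-|+|B'-s_+|)/L}\,\mathbb W(ds),\tag{6}$$

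where distances to a block refer to its centre. Setting $m_B=AL$ and summing over $B,B'$ proves (5).

For the particle numbers we use a maximal-block argument, as in Ruelle's superstability estimates [13]. Suppose $N_{B_0}>AL$. Choose $B$ in $z^{18}$ to maximize $N_Be^{-|B-B_0|/L}$. Then

$$|B-B_0|\le3JL,\qquad m:=N_B\in(AL,8L^3],\qquad N_{B'}\le me^{|B-B'|/L}.$$

Apply (6) to all $m$ particles of $B$, with a window of length $\beta/2$. Summing over $B'$ leaves at most

$$CmL^{-3}e^{-|B-s_-|/2L}e^{|s_+-s_-|/2L}\,\mathbb W(ds)$$

per particle. There are $m!$ orderings. By Cauchy–Schwarz, the probability of this situation is at most $C^m\Pi_m^{1/2}$. Here $\Pi_m$ is the probability that $m$ independent walks, with initial density proportional to $e^{-|B-x|/2L}$, do not meet in time $\beta/2$.

More than half of the walks visit the outside of the cube of radius $\varrho L$ about $B$ with probability at most $2^m(Ce^{-c\varrho})^{m/2}$. Cover that cube by at most $m/4$ cubes of side $a\le C\varrho Lm^{-1/3}$. Whenever half the walks are inside, at least $m/8$ disjoint pairs share a small cube.

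Each such pair meets within time $a^2$ with probability at least $c/a$. This is because its expected time together is at least $c/a$, while the Green function is bounded. Iterating over $cL^2/a^2$ time steps gives

$$\Pi_m\le2^m(Ce^{-c\varrho})^{m/2}+e^{-cm^2/(\varrho^3L)}.$$

Choose $\varrho$ and then $A$ so that $C^m\Pi_m^{1/2}\le e^{-m}$ for $m>AL$. Summing over $m$, $B$ and the three times finishes the proof. ∎

**Lemma 3.** There is an absolute $K_0$ such that, outside a rare event, each cell of $z$ has at least $cL$ particles at time $0$ within $rL/5$ of its centre.

*Proof.* Let $B$ be the central block of the cell. Define its activity

$$\mathfrak a=\int_0^\beta N_B\,dv+\#\{\text{jumps touching }B\}.$$

Suppose $\mathfrak a<\eta_0L^3$, for a small absolute $\eta_0$. We insert into $B$ a closed worldline that winds $J$ times around the time circle.

Choose $J$ independent uniform points in the concentric half-size block. Join them cyclically by bridges of duration $\beta$, called legs, conditioned to stay in $B$. The killed kernel between such points is at least $cL^{-3}$. Hence the weight measure of these rooted loops is at least $(ce^K)^J$ times this probability law, and each leg has law at most $CL^{-3}\mathbb W$. These constants are absolute.

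A leg first meets an existing particle at time $0$, at a jump of that particle, or at one of its own jumps. This has probability at most $C\mathfrak a/L^3\le1/100$. Two legs meet with probability $O(1/L)$: on each half of the period, one of them has conditional law at most $CL^{-3}\mathbb W$ given the other.

Legs with no common endpoint variable are independent. Apply the Lovász local lemma [14] with parameter $1/10$ for the single-leg events and $J^{-2}$ for the pair events. It shows that no meeting occurs with probability at least $2^{-J}$.

The total insertion weight is thus at least $(ce^K/2)^J\ge L^5$ for $K\ge K_0$. In a resulting configuration, the root of the inserted loop can be chosen in at most $8L^3$ ways. Therefore

$$\mathbb P_D(\mathfrak a<\eta_0L^3)\le8L^{-2}.$$

Now split the activity among the strands on $[-\beta/2,0]$ and $[0,\beta/2]$. By (5), those with more than $4\beta$ jumps or diameter above $rL/10$ contribute at most $CL^3e^{-cr}$ in expectation. Since $J^6e^{-cr}\to0$, outside a rare event the other strands contribute at least $\eta_0L^3/2$ for every cell. Each contributes at most $5\beta$ and lies within $rL/10$ of $B$ at time $0$. This gives at least $\eta_0L/20$ particles. ∎

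### Mobile strands

From now on the window is $[-\tau,\tau]$. A trajectory is *regular* if:

- it makes at most $20\tau$ jumps, and fewer than $J$ in each unit of time;
- it stays within $R$ of its start;
- its jumps are at least $\varepsilon$ from each other and from $0,\pm\tau$.

Two trajectories *conflict* if they meet, or if they have jumps touching a common site less than $\varepsilon$ apart.

A regular strand is a *candidate* if all sites within $R$ of $s_-$ are clean, $|s_+-s_-|\le rL$, and no other particle is within $\sqrt L$ of it at times $\pm\tau$. We assign it to the cell of $s_-$. Its *test trajectory* consists of bridges from $s_-$ to $u$ and from $u$ to $s_+$, where the time-zero point $u$ is uniform within distance $4rL$ of $s_-$.

Mark each candidate independently with probability $L^{-9/10}$. Then reveal information in three steps.

1. Reveal everything except the interiors of the marked strands and the time-zero Fock states of clean sites.
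2. Reveal the marked strands of every cell that has more than $L^{1/8}$ of them.
3. Repeatedly reveal any marked strand whose test trajectory has probability above $10^{-4}$ of being irregular or conflicting with a revealed worldline.

Call the remaining strands *mobile*, and let $\mathcal F$ be the revealed information. Let $\nu_i$ be the bridge law of mobile strand $i$, conditioned on regularity and on having no conflict with revealed worldlines.

Replacing marked strands by regular, conflict-free trajectories with the same endpoints preserves niceness and candidacy. Each revealing decision uses only information already revealed. Consequently, given $\mathcal F$, the mobile strands have exactly the law

$$\mathbb P_{\mathcal F}=\bigotimes_i\nu_i\ \text{ conditioned on no mutual conflict}.\tag{7}$$

Given these strands, the time-zero Fock states of clean sites are independent, with laws $g_0^2$ or $g_1^2$.

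A region is *open* if each of its cells has at least $L^{1/20}$ mobile strands.

**Lemma 4.** The event that $z$ is not open is rare.

*Proof.* We may assume that $z^{20}$ is clean and that the events of Lemmas 2 and 3 hold. All strands meeting $z^{10}$ are then regular. For $|x|\le5rL$,

$$p_\tau(x)\ge c\tau^{-3/2}e^{-Cr^2/\theta}=L^{-3-o(1)}.\tag{8}$$

A test trajectory is therefore regular with probability $1-o(1)$, when $L$ is large and then $t$ is small.

Let $s,s'$ be regular, with $s$ of diameter at most $rL/10$. Set $\chi(s,s')=1$ if they are within $\sqrt L$ at time $\tau$ or $-\tau$. Otherwise let $\chi(s,s')$ be the probability that the test trajectory of $s$ is regular and conflicts with $s'$. Set $\chi=0$ for all other pairs.

Only $O(\tau)$ relative translations make two regular trajectories conflict. Also $\chi$ is translation invariant and $L^{3/2}\le\tau$. Hence the $\nu$-integral of $\chi$ in either variable is at most $C\theta$.

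For a cell $\Omega$, let $\Xi=\sum\chi(s,s')$, summed over $s\ne s'$ with $s(0)\in\Omega$. Expand $\Xi^{40}$ according to which strands coincide, which gives graphs with 40 edges. In each component keep a spanning tree and bound the other factors by one. By (5), each component contributes at most $C\theta r^3L$. Thus

$$\mathbb E_D[\mathbf 1_z\Xi^{40}]\le C(\theta r^3L)^{40}.$$

So $\Xi>\sqrt\theta L$ has probability at most $Cr^{120}J^{-10}$. The number of strands with $s(0)\in\Omega$ and diameter above $rL/10$ has mean at most $Cr^3Le^{-cr}$. Both estimates allow a union bound over the $O(J^6)$ cells.

Of the strands supplied by Lemma 3, all but $o(L)$ therefore have small diameter and $\sum_{s'}\chi(s,s')<10^{-5}$. These are candidates of $\Omega$ that step 3 never reveals. With probability $1-O(e^{-cL^{1/10}})$, at least $L^{1/20}$ of them are marked. Finally, (5) and Markov's inequality show that step 2 affects $\Omega$ with probability at most $Cr^3L^{-1/40}$. ∎

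### Routes through open regions

Index the regions by a torus of side $N_0$. A *route* is a path of open regions with steps of maximum norm one. For routes $\gamma,\gamma'$, define

$$S(\gamma,\gamma')=\sum_{z\in\gamma,\,z'\in\gamma'}e^{-|z-z'|}.$$

**Lemma 5.** Let $z_2-z_1=(N,v)$, with $v\in\mathbb Z^2$, $|v|\le N$ and $N_0/200\le N\le N_0/100$. There is an absolute $\alpha>0$ such that, with probability at least $1/2$, some $\mathcal F$-measurable law on routes from $z_1$ to $z_2$ satisfies

$$\mathbb E_{\gamma,\gamma'}e^{\alpha S(\gamma,\gamma')}\le8$$

for two independent samples.

*Proof.* We use a multiscale path in the manner of Ref. [10]. Take all tent functions $(1-|j/2^m-i|)_+$, with integers $i$ and $m\ge0$, that are supported in $[0,N]$. Multiply each by $2^{3m/4}/20$ and by an independent uniform vector in $[-1,1]^2$. Let $X(j)$ be their sum plus $jv/N$.

The function $X$ is 2-Lipschitz. Round the points $(j,X(j))$ and join them into a nearest-neighbour path $\Gamma$. For two independent copies,

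$$S_0:=\sum_{y\in\Gamma,\,y'\in\Gamma'}e^{-|y-y'|/3}\le C\sum_jf_j,\qquad f_j=e^{-c|X(j)-X'(j)|}.$$

Let $j_1<\dots<j_l$, put $j_0=0$, and set $G_i=\min(j_i-j_{i-1},N-j_i)$. If $2^{m+1}\le G_i<2^{m+2}$, some tent of scale $m$ is at least $1/2$ at $j_i$ and vanishes up to $j_{i-1}$. Integrating its vector, for $i=l,\dots,1$ in turn, gives

$$\mathbb E\prod_if_{j_i}\le\prod_iC(1+G_i)^{-3/2}.$$

The sum over the indices is at most $C^l$. Expanding $\prod_j(1+C\alpha'f_j)$ shows that $\mathbb Ee^{\alpha'S_0}\le2$ for small $\alpha'$.

A *cluster* is a nearest-neighbour component of non-open regions. By Lemma 4 and counting connected sets, with probability at least $3/4$ no cluster contains or surrounds $z_1$ or $z_2$, and none has diameter above $N_0/100$. On this event we can work in a chart of $\mathbb Z^3$.

The exterior vertex boundary of a finite connected subset of $\mathbb Z^3$ is connected under steps of maximum norm one [15]. Detouring along these boundaries turns $\Gamma$ into a route $\gamma$. Each $z\in\gamma$ either lies on $\Gamma$ or borders a cluster that meets $\Gamma$. Let $l(z)$ be zero in the first case and the size of that cluster in the second. Then $\mathrm{dist}(z,\Gamma)\le l(z)$.

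Pairs with $|z-z'|\ge l(z)+l(z')$ contribute at most $CS_0$ to $S$. Charge every other pair to the larger of its clusters, $\mathcal K$. That cluster lies within $4|\mathcal K|$ of both $\Gamma$ and $\Gamma'$, and its total charge is at most $C|\mathcal K|$.

Distinct clusters are disjoint. By Lemma 4, the environment average of $e^{\alpha S}$ on our event is therefore at most

$$\exp\Big(C\alpha S_0+\sum_{\mathcal K}\eta^{|\mathcal K|}(e^{C\alpha|\mathcal K|}-1)\Big)\le e^{C'\alpha S_0}.$$

The sum runs over connected sets within $4|\mathcal K|$ of both paths. For the last inequality, associate with each such set a nearby pair $y\in\Gamma$, $y'\in\Gamma'$ with $|y-y'|\le9|\mathcal K|$. Each pair receives at most $C^l$ sets of size $l$.

For small $\alpha$, the full average is at most 2. Markov's inequality finishes the proof. ∎

### Long-range order

Fix $\mathcal F$. A site $u$ is *accessible* to a mobile strand if its test trajectory through $u$ is regular and free of conflicts with revealed worldlines with probability at least $1/2$. By step 3, at least three quarters of its own cell, and of each adjacent cell, are accessible.

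Given a route, fix a sequence of distinct, successively adjacent cells $\Omega_0,\dots,\Omega_m$ inside it, running from $z_1$ to $z_2$. Choose a mobile strand $i_j$ uniformly from each $\Omega_j$, and write $I=(i_0,\dots,i_m)$.

Define independent *links* as follows. For $1\le j\le m$, link $j$ chooses $u_j\in\Omega_j$ uniformly among the sites accessible to both $i_{j-1}$ and $i_j$. It then samples two trajectories conditioned to be at $u_j$ at time $0$: a *first* one from $\nu_{i_j}$ and a *second* one from $\nu_{i_{j-1}}$. Link $0$ has only a first trajectory, through a uniform accessible $u_0\in\Omega_0$. Link $m+1$ has only a second trajectory, through a uniform accessible $u_{m+1}\in\Omega_m$.

Sample the other mobile strands from their laws $\nu_i$. Together with the first trajectories they form a configuration $\omega$, and together with the second they form $\omega'$. Condition on both being conflict-free. At time $0$, $\omega'$ differs from $\omega$ only in that a particle has moved from $u_0$ to $u_{m+1}$.

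**Lemma 6.** On the event of Lemma 5, average this coupling over $I$ and the route. The laws of $\omega$ and $\omega'$ then have densities with second moment at most 8 with respect to $\mathbb P_{\mathcal F}$.

*Proof.* Put $\Theta=e^{Cr^2/\theta}=L^{o(1)}$. By (8), each link trajectory has density at most $\Theta$ with respect to its $\nu_i$, and $\nu_i$ has density at most $\Theta$ with respect to the free bridge. At time distance $v$ from the nearer end, the position probabilities and jump intensities of that bridge are at most $\Theta v^{-3/2}$.

Regular trajectories of different mobile strands cannot conflict within time $\sqrt L/(10J)$ of the ends. A regular trajectory visits at most $J$ sites per unit time. So, whatever the value of one trajectory, another conflicts with it with probability at most

$$\kappa=C\Theta^3J\sum_{v\ge\sqrt L/(20J)}v^{-3/2}=L^{-1/4+o(1)}.$$

Fix two chains $I,I'$ on routes $\gamma,\gamma'$. Consider the following independent variables: the set $O$ of all mobile strands, and the two sets of links $\mathcal L,\mathcal L'$. Forbid conflicts within $O$. Between $\mathcal L$ and $O\setminus I$, and within $\mathcal L$, forbid the conflicts that would occur in $\omega$ or $\omega'$. Do the same for $\mathcal L'$. Each variable is then constrained with at most $n_*=L^{1/8+o(1)}$ others, all within three regions of it.

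Let $\mathcal Z(U)$ be the probability that all constraints within a set $U$ of variables hold. Since $n_*\kappa\to0$, the tree-graph bound and the Kotecký–Preiss theorem [16] give

$$\log\mathcal Z(U)=\sum_{X\subset U}\psi(X),\qquad\sum_{X\ni v}|\psi(X)|e^{3|X|}\le Cn_*\kappa,\tag{9}$$

where only sets $X$ connected by constraints contribute.

Put $U_I=(O\setminus I)\cup\mathcal L$. Let $\phi_j$ be the density of the first trajectory of link $j$ with respect to $\nu_{i_j}$. The density of $\omega$ with respect to (7) is

$$F_I(\omega)=\frac{\mathcal Z(O)}{\mathcal Z(U_I)}\prod_j\phi_j(\omega_{i_j})\;\Pr(\omega'\text{ is conflict-free}\mid\omega),$$

where $\Pr$ refers to the independent links.

In $\mathbb E_{\mathcal F}F_IF_{I'}$, drop all constraints between the two chains. Also drop all constraints on links whose first strand lies in $I\cap I'$. Each shared strand then contributes $\int\phi\phi'\,d\nu_i\le\Theta$. Let $U_*$ consist of $O\setminus(I\cup I')$ and the remaining links. We obtain

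$$\mathbb E_{\mathcal F}F_IF_{I'}\le\Theta^{|I\cap I'|}\frac{\mathcal Z(O)\mathcal Z(U_*)}{\mathcal Z(U_I)\mathcal Z(U_{I'})}.$$

Insert (9). A set $X$ cancels if it avoids the dropped links and also avoids either $I\cup\mathcal L$ or $I'\cup\mathcal L'$. Every surviving set therefore joins a chain variable on $\gamma$ to one on $\gamma'$, a dropped link counting for both. There are $O(J^6)$ chain variables per region, so the logarithm of the ratio is at most $L^{-1/8+o(1)}S(\gamma,\gamma')$.

The two chains pick the same strand with probability at most $L^{-1/20}$ in each shared cell, independently. Averaging over $I,I'$ thus gives at most $\exp(L^{-1/30}S)$. Lemma 5 applies once $L^{-1/30}\le\alpha$. Exchanging first and second trajectories gives the same bound for $\omega'$. ∎

*Proof of Theorem 2.* For Fock configurations $\xi,\zeta$, let

$$\Psi(\xi,\zeta)=Z^{-1/2}\langle\xi|e^{-\beta H/2}|\zeta\rangle\ge0.$$

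Then $\Psi^2$ is the joint law of the Fock states at times $0$ and $\beta/2$.

Fix a Fock state $f$ in the sector of $g_0$, and let $f^+$ be $f$ with one more $\sigma_*$ atom. Extend the coupling to time-zero Fock configurations $\xi,\xi'$. At $x=u_0$ and $y=u_{m+1}$, use $f$ or $f^+$ as the sector requires. At all other clean sites, use the same sample in both. This multiplies the densities by at most a constant, and $\xi'$ arises from $\xi$ by moving one $\sigma_*$ atom between $x$ and $y$.

Integrate over the event of Lemma 5. We obtain a measure $\mathfrak m$ on $(x,y,\xi,\zeta)$ of mass at least $1/2$. Its $(\xi,\zeta)$ and $(\xi',\zeta)$ marginals have densities $G,G'$ with respect to $\Psi^2$. By Lemma 6 and Jensen's inequality, their second moments are at most some $C_1$.

Hence $\mathfrak m(G\le8C_1,\ G'\le8C_1)\ge1/4$. Each atom in this set has mass at most $8C_1\Psi(\xi,\zeta)\Psi(\xi',\zeta)$. The matrix element that moves the atom is at least one, so

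$$\sum_{x\in z_1,\,y\in z_2}\langle a^\dagger_{y\sigma_*}a_{x\sigma_*}\rangle\ge\frac1{32C_1}.$$

This holds for a fixed positive fraction of all pairs of regions, and all other terms are nonnegative. The condensate density is therefore at least $cR^{-6}$, uniformly in large $V$ and in $K\in[K_0,K_1]$.

It remains to match the filling. Let $P(K)$ be the pressure of (4) at $\beta=L^2$. After rescaling and subtracting the background, the pressure of $H$ tends to $P(K)$ as $V\to\infty$ and then $t\to0$. To see this, cut the torus into boxes of side about $\ell$, which costs $O(1/\ell)$ by (3). Apply first-order degenerate perturbation theory in each box, and then let $\ell\to\infty$.

Let $A_0=A(K_0+1)$. Lemma 2, applied to (4) itself, bounds the density by $2A_0/L^2$ for $K\in[K_0,K_0+1]$.

Now take $K_1=K_0+250A_0$. A coherent product state of density $\lambda/12$ gives $P(K_1)\ge K_1^2/(24L^4)$. Comparison with the ideal gas gives $P(-1)\le CL^{-5}$. The secant slope in $\lambda$ between these two points therefore exceeds $5A_0/L^2$ for large $L$.

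For small $\bar\delta$, choose $L$ with $3A_0\le\bar\delta L^2\le4A_0$. By convexity, the prescribed filling corresponds to some $K\in[K_0,K_1]$ for small $t$ and large $V$. Thus $\sigma_*$ is condensed at $T=w^2t/L^2\ge w^2t\bar\delta/(4A_0)$. ∎

## Results

### Antiferromagnetic interactions

**Theorem 3.** Let $0<U_2<U_0/2$, $\rho=k+\delta$ and $|q|<U_2/(k+1)$. For $j=0,\dots,k$, let $b$ be sufficiently close to $(j+1)U_2$. For all sufficiently small $t$, the following hold, with $M_z$ given up to $O(t^{1/4})$ for $T\le\sqrt t$.

| Case | $M_z$ | Every $0<\delta<1$ | If $\bar\delta<\delta_0$ |
|---|---|---|---|
| $k-j$ even | $j+\delta$ | $T_c^{-1}=T_c^{0}=0$ | $T_c^{+1}>0$ |
| $k-j$ odd | $j+1-\delta$ | $T_c^{+1}=T_c^{0}=0$ | $T_c^{-1}>0$ |

*Proof.* At $q=0$ and $b=(j+1)U_2$, the levels of $h$ are, up to a constant,

$$\tfrac12n(n-1)-U_2n+\tfrac{U_2}2(S-j)(S-j-1)+b(S-M),$$

where $|M|\le S\le n$ and $n-S$ is even.

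For $n\ge j$, the ground state has $M=S\in\{j,j+1\}$, chosen by parity, and a gap of at least $U_2$. The quadratic Zeeman term has spectral width $|q|n<U_2$ for $n=k,k+1$. It therefore leaves the ground-state sectors unchanged, and each ground state is unique within its sector. Hence $\sigma_*=(-1)^{k-j}$.

At $q=0$, the second differences of $E_n$ are at least one. At distance $m\ge1$ from $\{k,k+1\}$, $E_n$ thus lies at least $m(m+1)/2$ above the line through $E_k$ and $E_{k+1}$.

Turning on $q$ changes $E_n$ by $qn/2$, plus an error of at most $|q|n/2$. This lowers the height above the line by at most $|q|(k+1)(m+1)<(m+1)/2$. So (H) holds, and Theorems 1 and 2 apply. ∎

The theorem includes $^{23}$Na, for which $U_2/U_0\simeq0.037$. For $\rho=2+\delta$ with small $\delta$, $T_c^{-1}$ is zero at $M_z\simeq\delta$, positive at $M_z\simeq2-\delta$, and zero again at $M_z\simeq2+\delta$. This is the abnormal increase with magnetization reported in Ref. [2]. In the middle window, the minority component condenses while the majority is uncondensed at every temperature. At the filling $\rho=2.5$ used in Ref. [2], the theorem gives an exact zero of $T_c^{-1}$ at $M_z\simeq1/2$.

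The zeros of $T_c^{-1}$ occur where $(\rho-M_z)/2$ is an integer. At $q=0$ this means that every site holds the same number of singlet pairs, so moving an $m_F=-1$ atom costs a finite energy. For general $k$, there are at least $\lceil k/2\rceil$ windows of positive magnetization with $T_c^{-1}>0$, separated by such zeros.

### Ferromagnetic interactions

**Theorem 4.** Let $-U_0<U_2<0$, $\rho=k+\delta$ with $k\ge1$, and $j=0,\dots,k-1$. Fix $b/q$ in one of the intervals below. Take $q>0$ sufficiently small, and then $t$ sufficiently small. With $M_z$ understood as in Theorem 3, the following hold.

| Range of $b/q$ | $M_z$ | Every $0<\delta<1$ | If $\bar\delta<\delta_0$ |
|---|---|---|---|
| $\big(\frac{2j-1}{2k-1},\frac{2j+1}{2k+1}\big)\cap[0,\infty)$ | $j$ | $T_c^{+1}=T_c^{-1}=0$ | $T_c^{0}>0$ |
| $\big(\frac{2j+1}{2k+1},\frac{2j+1}{2k-1}\big)$ | $j+\delta$ | $T_c^{0}=T_c^{-1}=0$ | $T_c^{+1}>0$ |

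*Proof.* At $b=q=0$, the ground multiplet has $S=n$, and $E_n=(1+U_2)n(n-1)/2$ is strictly convex. The first part of (H) therefore holds for small fields.

In this multiplet, $\langle n_0\rangle=(n^2-M^2)/(2n-1)$. The first-order energy shift is

$$q\,\frac{n(n-1)+M^2}{2n-1}-bM.$$

Its minimizer changes from $M$ to $M+1$ at $b/q=(2M+1)/(2n-1)$. The thresholds for $n=k$ and $n=k+1$ interlace, since for $0\le j\le k-1$,

$$\frac{2j+1}{2k+1}<\frac{2j+1}{2k-1}\le\frac{2j+3}{2k+1}.$$

Equality holds only at $j=k-1$. Thus $(M_0,M_1)=(j,j)$ in the first row and $(j,j+1)$ in the second. Theorems 1 and 2 apply. ∎

This includes $^{87}$Rb and $^7$Li. For $\rho=2+\delta$ with small $\delta$, $T_c^0$ is positive at $M_z\simeq0$, zero at $M_z\simeq\delta$, positive at $M_z\simeq1$, and zero at $M_z\simeq1+\delta$. This is the fall, rise and final fall found in Ref. [2], with the local minimum now an exact zero. For general $k$, there are at least $k$ separated windows with $T_c^0>0$.

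## Discussion

Both anomalies seen in BDMFT are properties of the three-dimensional spin-1 Bose–Hubbard model itself. At strong coupling they have a common cause. The magnetization steps of sites with $k$ and $k+1$ atoms interlace, and only the component that connects the two ground states can condense. This gives exact zeros of the critical temperatures, repeated re-entrance, and a phase in which only the minority component is condensed.

The results have four limitations.

- The thresholds on $t$ and $\bar\delta$ are not explicit, so we do not claim the numerical parameter values of Ref. [2].
- The zeros are proved at every non-integer filling, but condensation only near integer filling. Condensation at $\rho=2.5$, and at integer filling near the Mott tip, is not proved.
- We control the magnetization through the field, and exhibit condensation at one positive temperature for each field.
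- We do not treat the fields at which the single-site levels cross, where several components may condense together.

## References

1. T. Isoshima, T. Ohmi and K. Machida, J. Phys. Soc. Jpn. **69**, 3864 (2000); C. Frapolli et al., Phys. Rev. Lett. **119**, 050404 (2017).
2. X. Zan, J. Liu, J. Wu and Y. Li, arXiv:1711.05470.
3. A. A. Svidzinsky and S. T. Chui, Phys. Rev. A **68**, 043612 (2003).
4. M. Mobarak and A. Pelster, arXiv:1310.0600.
5. A. Imambekov, M. Lukin and E. Demler, Phys. Rev. Lett. **93**, 120405 (2004).
6. H. Katsura and H. Tasaki, Phys. Rev. Lett. **110**, 130405 (2013).
7. R. Fernández, J. Fröhlich and D. Ueltschi, Commun. Math. Phys. **266**, 777 (2006).
8. F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978); M. Aizenman et al., Phys. Rev. A **70**, 023612 (2004).
9. OpenAI, *Ground-state condensation in the dilute hard-sphere gas* and *Bose–Einstein condensation at positive temperature in the dilute hard-sphere gas*, preprints, github.com/openai/math (2026).
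10. I. Benjamini, R. Pemantle and Y. Peres, Ann. Probab. **26**, 1198 (1998); O. Häggström and E. Mossel, ibid., 1212.
11. E. Abbe, L. Massoulié, A. Montanari, A. Sly and N. Srivastava, Math. Stat. Learn. **1**, 227 (2018); C. Garban and T. Spencer, J. Math. Phys. **63**, 093302 (2022).
12. M. T. Barlow, *Random Walks and Heat Kernels on Graphs* (Cambridge University Press, 2017).
13. D. Ruelle, Commun. Math. Phys. **18**, 127 (1970).
14. N. Alon and J. H. Spencer, *The Probabilistic Method* (Wiley), Lemma 5.1.1.
15. Á. Timár, Proc. Amer. Math. Soc. **141**, 475 (2013).
16. O. Penrose, in *Statistical Mechanics: Foundations and Applications* (Benjamin, 1967); R. Kotecký and D. Preiss, Commun. Math. Phys. **103**, 491 (1986).
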